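\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\Ker}{{\rm Ker}}
\newcommand{\ol}{\overline}
\newcommand{\sms}{\smallsetminus}

\newtheorem{Defi}{Definition}[section]
\newtheorem{Rem}[Defi]{Remark}
\newtheorem{Lemma}[Defi]{Lemma}
\newtheorem{Thm}[Defi]{Theorem}
\newtheorem{Prop}[Defi]{Proposition}

\begin{document}

\keywords{Belyi's theorem, complete curves in moduli space, Kodaira
fibration, Galois action}
\subjclass[2020]{14H10, 14H57, 32G15}

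\title{Exceptional curves in moduli space and Belyi's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete curve in the moduli space $M_g$ of smooth curves is
exceptional if it can be contracted to a point. We prove that a smooth
projective curve can be defined over a number field if and only if it
is isomorphic to an exceptional curve in some $M_g$.
\newline
Every number field is the field of definition of an exceptional
projective line. The Kodaira fibrations lying over our curves are
infinitesimally rigid, and their fundamental groups detect every element
of $G_\QQ$ other than the identity and complex conjugation.
\end{abstract}
\maketitle

\section*{Introduction}

Let $M_g$ be the coarse moduli space of smooth projective curves of
genus $g$. It is a variety over $\QQ$, so a curve in $M_g$ that cannot be
moved is defined over a number field. One may ask conversely which
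curves over number fields arise in this way.
\par
For curves with cusps the answer comes from Belyi's theorem
(\cite{Be79}). Diaz, Donagi and Harbater showed that every curve over
$\ol{\QQ}$ is birational to a Hurwitz space (\cite{DDH89}). Ellenberg and
McReynolds showed that it is birational to a Teichm\"uller curve
(\cite{EM12}), and Teichm\"uller curves are rigid (\cite{Mc09}). For
rigid curves in $\ol{M}_{0,n}$ see \cite{CT12}. All these curves run into
the boundary of moduli space.
\par
Much less is known about {\em complete} curves in $M_g$. The basic
examples come from Kodaira fibrations (\cite{Ko67}), i.e.\ from
non-isotrivial families of smooth curves over a projective curve. Oort
found complete rational curves in $M_g$ (\cite{Oo74}), and Catanese and
Rollenske found rigid Kodaira fibrations (\cite{CR09} Cor.\ 6.6). To our
knowledge it has been open which curves occur as rigid complete curves
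in $M_g$. We show that the field of definition is the only restriction.
This remains true if one asks for a closed embedding and for a very
strong form of rigidity: the curve is {\em exceptional}, i.e.\ it can be
blown down in the category of complex spaces.
\par\medskip
{\bf Theorem \ref{mainThm}} {\it
Let $B$ be a smooth projective geometrically connected curve over a
number field $K$. Then for some $g$ there is a closed embedding
$j: B \to (M_g)_K$ whose image is exceptional. Hence a smooth projective
complex curve can be defined over $\ol{\QQ}$ if and only if it is
isomorphic to an exceptional curve in some $M_g$.}
\par\medskip
The absolute Galois group $G_\QQ$ permutes the exceptional curves.
M\"oller proved that it acts faithfully on embedded Teichm\"uller curves
of genus $0$ (\cite{Mo05}). For complete curves we can prescribe the
stabilizer.
\par\medskip
{\bf Theorem \ref{fieldThm}} {\it
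For every number field $K \subset \ol{\QQ}$ there is an exceptional
curve $Z \cong \PP^1$ in some $M_g$ whose stabilizer in $G_\QQ$ is $G_K$.
In particular $G_\QQ$ acts faithfully on the set of exceptional
projective lines.}
\par\medskip
The action can also be seen topologically. By \cite{BCG15} and
\cite{GJ15}, every $\sigma \in G_\QQ$ other than the identity and complex
conjugation changes the fundamental group of some surface covered by a
product of curves. For Kodaira fibrations, Gonz\'alez-Diez showed that
every $\sigma \neq 1$ changes the complex structure of some universal
cover (\cite{Go20}). We show that the fundamental group changes as well.
\par\medskip
{\bf Theorem \ref{piThm}} {\it
Let $\sigma \in G_\QQ$ be neither the identity nor complex conjugation.
Then there is a Kodaira fibred surface $X$ over $\ol{\QQ}$ with
$H^1(X,T_X)=0$ such that $\pi_1(X)$ and $\pi_1(X^\sigma)$ are not
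isomorphic.}
\par\medskip
The construction runs as follows. We take a curve $C$ for which
$C \to C/\Aut(C)$ is a Belyi map, and a generating set $S$ of $\Aut(C)$
such that the points $sz$, $s \in S$, stay distinct for all $z \in C$.
Coverings of $C$ branched at these points trace out a complete curve in
$M_g$. This way of rigidifying Kodaira's construction is due to Catanese
and Rollenske. We add two things to it. The normal bundle of the curve
turns out to be negative (section \ref{Normal}). And by putting weights
on the branch points (section \ref{Weighted}) we can make its image in
$M_g$ equal to any given curve (section \ref{Every}).

\section{Exceptional curves} \label{Except}

Curves are smooth, projective and connected. They are complex curves
unless a ground field is named, and we fix $\ol{\QQ} \subset \CC$.

\begin{Defi}
A curve $Z$ in a normal complex space $V$ is {\em exceptional} if there
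is a proper holomorphic map $V \to V'$ onto a complex space that sends
$Z$ to a point $v$ and $V \sms Z$ isomorphically to $V' \sms \{v\}$.
\end{Defi}

\begin{Lemma} \label{overQbar}
An exceptional curve $Z \subset M_g$ has a neighbourhood in which $Z$ is
the only irreducible compact analytic set of positive dimension. It is
defined over $\ol{\QQ}$.
\end{Lemma}

{\bf Proof:} For the first claim take the preimage of a Stein
neighbourhood of $v$. Now consider $Z$ as a point of the Hilbert scheme
of the projective $\QQ$-variety $\ol{M}_g$. Nearby complex points
correspond to smooth connected curves in that neighbourhood, so they are
equal to $Z$. An isolated complex point of a scheme of finite type over
$\QQ$ is algebraic.
\hfill $\Box$
\par\medskip
A vector bundle on a curve is {\em negative} if its dual is ample. We
use the following three results.
\begin{itemize}
\item[(N1)] A vector bundle on a curve is negative if and only if all its
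non-zero subbundles have negative degree (\cite{Ha71}). Negativity can be
tested after pullback by a finite covering.
\item[(N2)] A curve with negative normal bundle in a complex manifold is
exceptional (\cite{Gr62}).
\item[(N3)] If $f: X \to R$ is a Kodaira fibration, then
$f_*\omega_{X/R}^{\otimes 2}$ is ample (\cite{EV90}). Dually,
$R^1f_*T_{X/R}$ is negative.
\end{itemize}

\section{Weighted curves} \label{Weighted}

\begin{Defi} \label{weightDef}
A {\em weighted curve} is a pair $(C,a)$, where $C$ is a curve of genus
$h \geq 2$ with automorphism group $G$ and $a: G \to \ZZ$ is a function
with support $S$, such that the following holds.
\begin{itemize}
\item[(W1)] $C/G \cong \PP^1$, and $C \to C/G$ has three branch values.
\item[(W2)] $S$ contains $1$ and generates $G$.
\item[(W3)] For $s,s' \in S$ and $\gamma \in G$, the automorphism
$s^{-1}\gamma s'\gamma^{-1}$ is trivial or has no fixed point.
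\item[(W4)] $\sum_s a(s) = 0$, different values of $a$ have different
absolute values, and the value $a(1)$ is taken only at $1$.
\end{itemize}
We put $H_a = \{\gamma \in G \mid a(\gamma s \gamma^{-1}) = a(s)
\text{ for all } s \in G\}$.
\end{Defi}

An isomorphism $(C,a) \to (C',a')$ is an isomorphism $\gamma: C \to C'$
with $a'(\gamma s\gamma^{-1}) = a(s)$ for all $s \in G$. For $z \in C$ let
$$ D_z = \sum_{s \in S} a(s) \cdot sz. $$
This divisor has degree $0$. By (W3) its $r = |S|$ points are distinct.
\par
Let $t$ be the number of values of $a$ on $S$. We fix a prime
$p > 42(2h-2+r)$ that divides none of the non-zero integers of the form
$a(s)$ or $a(s)^{t!} - a(s')^{t!}$. Let $Y_z \to C$ be the covering obtained by
adjoining the $p$-th roots of all rational functions $\phi$ with
$$ {\rm div}(\phi) \in \ZZ D_z + p\,{\rm Div}(C). $$
It corresponds to the space $W_z \subset H^1(C \sms Sz, \FF_p)$ of those
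classes whose values on the loops around the points $sz$ form a multiple
of the vector $(a(s))_{s \in S}$. Since $\deg D_z = 0$, we have
$\dim W_z = 2h+1$. So the deck group $A$, which is dual to $W_z$, has
order $p^{2h+1}$, and the local monodromy at $sz$ is $a(s)e$ for a fixed
element $e \neq 0$ of $A$. The genus $g$ of $Y_z$ is given by
$$ 2g-2 = p^{2h+1}\bigl(2h-2+r(1-1/p)\bigr). $$

\begin{Lemma} \label{isoLemma}
Let $(C',a')$ be a second weighted curve with the same $h$, the same $r$
and the same set of non-zero weights. Every isomorphism
$Y_z \to Y'_{z'}$ lies over an isomorphism $\gamma: C \to C'$ with
$\gamma(D_z) = D'_{z'}$. Conversely every such $\gamma$ lifts.
\end{Lemma}

{\bf Proof:} By the Hurwitz bound the index of $A$ in $\Aut(Y_z)$ is at
most $42(2h-2+r) < p$. Hence $A$ is the only Sylow $p$-subgroup of
$\Aut(Y_z)$. An isomorphism $Y_z \to Y'_{z'}$ therefore carries $A$ to
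$A'$ and descends to an isomorphism $\gamma: C \to C'$ that respects the
branch points. Write $\gamma(sz) = s'z'$. Local monodromies are respected
as well, so there is $u \in \FF_p^*$ with $a'(s') \equiv u\,a(s)$ for all
$s \in S$. Multiplication by $u$ permutes a set of $t$ non-zero residues,
whence $u^{t!}=1$. By the choice of $p$ we get $|a'(s')| = |a(s)|$, and
(W4) gives $a'(s') = a(s)$. The converse is clear from the definition of
$Y_z$.
\hfill $\Box$

\begin{Prop} \label{embedProp}
The map $z \mapsto [Y_z]$ induces a closed embedding $j: C/H_a \to M_g$.
\end{Prop}

{\bf Proof:} We first claim that
$$ \gamma(D_z) = D_{z'} \quad \Longleftrightarrow \quad
\gamma \in H_a \text{ and } z' = \gamma z. \eqno(1) $$
The implication from right to left is immediate. Suppose
$\gamma(D_z) = D_{z'}$. The weight $a(1)$ occurs only once, so
$z' = \gamma z$. For $s \in S$ there is then $s' \in S$ of the same weight
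with $\gamma s \gamma^{-1} z' = s'z'$. By (W3) we have
$\gamma s\gamma^{-1} = s'$, and so $\gamma \in H_a$.
\par
By $(1)$ and Lemma \ref{isoLemma} the map $j$ is well defined and
injective, and $\Aut(Y_z)$ is an extension of the stabilizer $(H_a)_z$ by $A$.
\par
Let $U \subset C$ be a small disc around $z$, stable under $(H_a)_z$. The
complement of the graphs of the $s \in S$ in $C \times U$ is topologically
a product. So the curves $Y_w$, $w \in U$, form a holomorphic family, and
$j$ is holomorphic. Let $\iota: U \to \cT$ be the classifying map to the
Kuranishi space of $Y_z$. Its derivative takes values in
$$ H^1(Y_z,T_{Y_z})^A = H^1(C,T_C(-Sz)). $$
Up to sign it sends $v \in T_zC$ to the image of $(ds(v))_{s \in S}$ under
the connecting map $\bigoplus_s T_{sz}C \to H^1(C,T_C(-Sz))$. The latter
is injective because $H^0(C,T_C) = 0$. After shrinking $U$ and $\cT$, the
map $\iota$ is therefore a closed embedding.
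\par
An automorphism of $Y_z$ lies over some $\gamma \in (H_a)_z$. It extends
to a lift of $\gamma \times \gamma$ to the whole family over $U$. Hence
$\Aut(Y_z)$ preserves $\iota(U)$ and acts on it through $(H_a)_z$. By
averaging, every invariant function on $\iota(U)$ extends to an invariant
function on $\cT$. Thus $U/(H_a)_z \to \cT/\Aut(Y_z)$ is a closed
embedding. The target is a neighbourhood of $[Y_z]$ in $M_g$, and this
proves the proposition.
\hfill $\Box$
\par\medskip
We denote the image of $j$ by $Z(C,a)$.

\section{The normal bundle is negative} \label{Normal}

Let $M_g[3]$ be the moduli space of curves with a symplectic level $3$
structure. It is a manifold with a universal family, and $M_g$ is its
quotient by ${\rm Sp}_{2g}(\FF_3)$. Let $\tilde{Z}$ be the reduced preimage
of $Z(C,a)$ in $M_g[3]$. Locally it is the disc $\iota(U)$ of the
preceding proof. So $\tilde{Z}$ is a disjoint union of smooth curves,
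which ${\rm Sp}_{2g}(\FF_3)$ permutes transitively.
\par
The triples consisting of a point $z \in C$, a basis of $W_z$ and an
$A$-orbit of level structures on $Y_z$ form a finite unramified covering
of $C$. Let $\zeta: R \to C$ be a connected finite unramified covering
that factors through it. Then $R$ is an unramified covering of a
component of $\tilde{Z}$, and the universal family pulls back to a Kodaira
fibration
$$ f: X \to R. \eqno(2) $$
The abelian group $A$ acts on $X$ over $R$. The quotient is $C \times R$,
and the branch locus $\Gamma$ is the disjoint union of the graphs
$\Gamma_s$ of the maps $s\zeta: R \to C$, $s \in S$. The normal bundle of
$\tilde{Z}$ pulls back to
$$ \cN = \cE/T_R, \quad \text{where} \quad \cE = R^1f_*T_{X/R} $$
and $T_R \to \cE$ is the Kodaira-Spencer map.

\begin{Lemma} \label{negLemma}
The bundle $\cN$ is negative.
\end{Lemma}

{\bf Proof:} Write $\cE = \cE^A \oplus \cE'$, where $\cE'$ is the sum of
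the non-trivial eigenbundles of $A$. The Kodaira-Spencer map lands in
$\cE^A$, so $\cN = \cN_0 \oplus \cE'$ with $\cN_0 = \cE^A/T_R$. By (N3)
the summand $\cE'$ is negative. It remains to treat $\cN_0$.
\par
Let $q: C \times R \to R$ be the projection and put $V = H^1(C,T_C)$. We
have $\cE^A = R^1q_*T_C(-\Gamma)$, and hence an exact sequence
$$ 0 \to \bigoplus_{s \in S} (s\zeta)^*T_C \to \cE^A \to
V \otimes \cO_R \to 0. \eqno(3) $$
Since $s\zeta$ is unramified, its derivative identifies $T_R$ with
$(s\zeta)^*T_C$. By the computation in the proof of
Prop.\ \ref{embedProp}, the image of the Kodaira-Spencer map then becomes
the diagonal in $T_R^{\oplus S}$. We obtain
$$ 0 \to T_R^{\oplus S}/T_R \to \cN_0 \to V \otimes \cO_R \to 0.
\eqno(4) $$
\par
We claim that the connecting map of $(4)$ is injective on $V$. The bundle
$\cE^A$ is the fibre product over $V \otimes \cO_R$ of the bundles
$R^1q_*T_C(-\Gamma_s)$. Each of these is the pullback under $s\zeta$ of
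the extension
$$ 0 \to T_C \to T_{\mathcal C}|_C \to V \otimes \cO_C \to 0, $$
where $\mathcal C$ is the total space of the Kuranishi family of $C$. The
connecting map $V \to H^1(C,T_C)$ of this extension is the identity. So
up to sign the connecting map of $(3)$ is
$$ V \to H^1(R,T_R)^{\oplus S}, \qquad
\xi \mapsto (\zeta^*s^*\xi)_{s \in S}. $$
If $\xi$ is killed by the connecting map of $(4)$, all entries of this
vector are equal. The trace shows that $\zeta^*$ is injective on
$H^1(C,T_C)$. By (W2) the class $\xi$ is therefore $G$-invariant. But by
(W1) the space $V^G$ is dual to the space of quadratic differentials on
$\PP^1$ with at most three simple poles, which is zero. This proves the
claim.
\par
Now let $\mathcal F \subset \cN_0$ be a non-zero subbundle of degree
$\geq 0$. Its intersection with $T_R^{\oplus S}/T_R$ is zero or has
negative degree, and its image in $V \otimes \cO_R$ has degree $\leq 0$.
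So $\mathcal F$ maps isomorphically onto a subsheaf of degree $0$ of a
trivial bundle. Such a subsheaf is trivial. Hence some $\xi \neq 0$ lifts
to a global section of $\cN_0$, contrary to the claim. We conclude by
(N1).
\hfill $\Box$

\begin{Prop} \label{excProp}
For every weighted curve, $Z(C,a)$ is exceptional in $M_g$.
\end{Prop}

{\bf Proof:} By Lemma \ref{negLemma}, (N1) and (N2) the components of
$\tilde{Z}$ can be contracted to points. The resulting normal complex
space is unique, so ${\rm Sp}_{2g}(\FF_3)$ acts on it. Its quotient is a
contraction of $Z(C,a)$ in $M_g$.
\hfill $\Box$

\section{Every curve over a number field occurs} \label{Every}

Let $B$ be a geometrically connected curve over a number field
$K \subset \ol{\QQ}$. We look for a weighted curve with $C/H_a = B_\CC$
whose construction is invariant under $\Aut(\CC/K)$.

\begin{Lemma} \label{SigmaLemma}
There is a finite $G_K$-stable set $\Sigma \subset B(\ol{\QQ})$ with at
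least two elements that is preserved by no automorphism of $B_\CC$ except
the identity.
\end{Lemma}

{\bf Proof:} Take a very ample line bundle on $B$ of degree $\geq 5$. If
the genus is positive, only finitely many automorphisms preserve its
class, and the non-trivial ones act non-trivially on its linear system.
If the genus is $0$, a general set of five or more points has no
symmetries. In both cases a general $K$-rational member of the linear
system will do.
\hfill $\Box$

\subsection{The curve $C$} \label{curveC}

Fix such a set $\Sigma$. Belyi's proof (\cite{Be79}) gives a map
$\beta_0: B \to \PP^1$ over $K$ such that its branch values and the set
$\beta_0(\Sigma)$ lie in $\{0,1,\infty\}$. Put
$$ J(x) = \frac{4(x^2-x+1)^3}{27x^2(x-1)^2}
= 1 + \frac{(x+1)^2(x-2)^2(2x-1)^2}{27x^2(x-1)^2} \eqno(5) $$
and $\beta = J \circ \beta_0$. Let $B_1 \to B_\CC$ be the maximal abelian
covering of exponent $2$ that is unramified outside $\Sigma$. Since
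$|\Sigma| \geq 2$, its branch set is all of $\Sigma$. The composite
$\beta_1: B_1 \to \PP^1$ with $\beta$ is a Belyi map. Its ramification
indices are all $3$ over $0$ and all $2$ over $1$. Let $d$ be its degree
and $G_1 \subset \Sym_d$ its monodromy group.
\par
Choose a multiple $m > d$ of $6$ and of all ramification indices of
$\beta_1$ over $\infty$, and put $n = (3m+4)/2$. By \cite{LO08}
(Lemma 2.1 and Thm.\ 5.3) there is exactly one covering
$P: \PP^1 \to \PP^1$ of degree $n$, up to isomorphism, that is branched
only over $0$, $1$ and $\infty$ and whose local monodromies there are
single cycles of lengths $m+3$, $m+2$ and $m$. Its monodromy group is
$\Sym_n$.
\par
Let $C \to \PP^1$ be the smallest Galois covering that dominates $\beta_1$
and $P$. Let $G \subset G_1 \times \Sym_n$ be its group,
$\rho: G \to \Sym_n$ the projection and $L = \Ker(\rho)$. Let
$H_1 \subset H \subset G$ be the subgroups with $C/H_1 = B_1$ and
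$C/H = B_\CC$.

\begin{Lemma} \label{groupLemma}
i) The curve $C$ has genus $\geq 2$, and $\Aut(C) = G$.
\newline
ii) If $\gamma \in G \sms \{1\}$ has a fixed point, then $\rho(\gamma)$
moves at least six letters.
\newline
iii) $G$ contains $1 \times \Alt_n$, and this is its only subgroup
isomorphic to $\Alt_n$. We have $H = (H \cap L) \times \Alt_n$ and
$H_1 = (H_1 \cap L) \times \Alt_n$.
\end{Lemma}

{\bf Proof:} Since $3$ divides $m+3$ and $2$ divides $m+2$, the inertia
groups of $C \to \PP^1$ have orders $m+3$, $m+2$ and $m$. So $\pi_1(C)$
is a normal subgroup of the hyperbolic triangle group with this
signature, and the quotient is $G$. By \cite{Si72} a triangle group whose
three orders are distinct and greater than $3$ is a maximal Fuchsian
group. Hence it is the full normalizer of $\pi_1(C)$, which gives i).
\par
The map $\rho$ is injective on the inertia groups and sends their
generators to cycles of length $\geq m \geq 6$. A non-trivial power of a
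cycle moves all its letters. This gives ii).
\par
We have $|G_1| \leq d! < n!/2$. So the kernel of $G \to G_1$ is a
non-trivial normal subgroup of $\Sym_n$ and contains $\Alt_n$, and every
copy of $\Alt_n$ in $G$ lies in this kernel. The character
${\rm sgn} \circ \rho$ defines the double covering of $\PP^1$ branched at
$1$ and $\infty$. By $(5)$ the function $\beta - 1$ is a square in
$\CC(B)$, so this character is trivial on $H$. Thus
$\rho(H) \subset \Alt_n$. As $H_1$ contains $1 \times \Alt_n$, we obtain
iii).
\hfill $\Box$

\subsection{The weights} \label{weights}

Consider the disjoint sets
$$ S_0 = \{1\}, \quad S_1 = (H_1 \cap L) \sms \{1\}, \quad
S_2 = (H \cap L) \sms H_1, $$
$$ S_3 = \{\gamma \in G \mid \rho(\gamma) \text{ is a transposition}\}. $$
Put $c = |S_3| = \binom{n}{2}|L|$. Let $a$ take the values
$$ c, \quad 2c, \quad 3c, \quad -(1+2|S_1|+3|S_2|) $$
on $S_0$, $S_1$, $S_2$, $S_3$ respectively, and the value $0$ elsewhere.

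\begin{Lemma} \label{weightLemma}
The pair $(C,a)$ is a weighted curve, and $H_a = H$.
\end{Lemma}

{\bf Proof:} (W1) holds by Lemma \ref{groupLemma} i). The set $S_3$ is a
union of cosets of $L$ and its image generates $\Sym_n$, so (W2) holds.
The image under $\rho$ of an element $s^{-1}\gamma s'\gamma^{-1}$ moves at
most four letters, so (W3) follows from Lemma \ref{groupLemma} ii). The
weights add up to $0$, and the last one has absolute value at most
$3|L| < c$. This gives (W4).
\par
Since $H_1$ is normal in $H$, conjugation by $H$ preserves each $S_i$.
Conversely let $\gamma \in H_a$. Then $\gamma$ normalizes
$H_1 \cap L = S_0 \cup S_1$ and $H \cap L = S_0 \cup S_1 \cup S_2$. By Lemma
\ref{groupLemma} iii) it normalizes $H_1$ and $H$. It therefore induces an
automorphism of $B_\CC$ that preserves the branch set $\Sigma$ of
$B_1 \to B_\CC$. This automorphism is trivial, i.e.\ $\gamma \in H$.
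\hfill $\Box$

\begin{Thm} \label{mainThm}
Let $B$ be a smooth projective geometrically connected curve over a
number field $K$. Then for some $g$ there is a closed embedding
$j: B \to (M_g)_K$ whose image is exceptional. Hence a smooth projective
complex curve can be defined over $\ol{\QQ}$ if and only if it is
isomorphic to an exceptional curve in some $M_g$.
\end{Thm}

{\bf Proof:} Lemma \ref{weightLemma} and Propositions \ref{embedProp} and
\ref{excProp} give a closed embedding $j: B_\CC \to M_g$ with exceptional
image. To descend it to $K$, we show that it commutes with every
$\sigma \in \Aut(\CC/K)$.
\par
Such a $\sigma$ acts on $\CC(B)$ and fixes $\beta$. Extend it to an
automorphism $\tau$ of an algebraic closure. Since $\Sigma$ is stable
under $\sigma$, the field $\CC(B_1)$ is stable under $\tau$. By the
uniqueness of $P$, so is the Galois closure of $P$. Hence $\tau$ is a
$\sigma$-semilinear automorphism of $C$ that normalizes $G$, $H$, $H_1$
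and $L$. The automorphism it induces on $G/L = \Sym_n$ is inner, because
$n \neq 6$. So $\tau$ preserves each $S_i$, and $\tau(D_z) = D_{\tau z}$.
The algebraic definition of $Y_z$ now shows that $Y_{\tau z}$ is isomorphic
to $Y_z^\sigma$. Thus $j(\sigma b) = \sigma j(b)$ for all $b \in B(\CC)$.
\par
The last sentence of the theorem follows from the first one and Lemma
\ref{overQbar}.
\hfill $\Box$

\begin{Rem} {\rm
The theorem concerns the coarse moduli space, as it must if $B$ has genus
$0$ or $1$. The family $(2)$ lives over a ramified covering $R$ of $B$. We
do not know whether every curve of genus $\geq 2$ over $\ol{\QQ}$ is
itself the base of a rigid Kodaira fibration.}
\end{Rem}

\section{Fields of definition of exceptional lines} \label{Galois}

We now recover the input of section \ref{Every} from the embedded curve.
In the case of Teichm\"uller curves the corresponding step is carried out
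in \cite{Mo05} by means of the Teichm\"uller metric. Here Lemma
\ref{isoLemma} suffices. We extend each $\sigma \in G_\QQ$ to $\CC$, and
we write $(C^\sigma,a^\sigma)$ for the conjugate weighted curve. With the
same prime $p$ we have $Z(C,a)^\sigma = Z(C^\sigma,a^\sigma)$.

\begin{Lemma} \label{recoverLemma}
Let $(C,a)$ be the weighted curve attached to $(B,\Sigma)$ in section
\ref{Every}, and let $\sigma,\sigma' \in G_\QQ$.
\newline
i) If $Z(C,a)^\sigma = Z(C,a)$, then $(C^\sigma,a^\sigma) \cong (C,a)$.
\newline
ii) If $(C^\sigma,a^\sigma) \cong (C^{\sigma'},a^{\sigma'})$, then
$(B^\sigma,\Sigma^\sigma) \cong (B^{\sigma'},\Sigma^{\sigma'})$ over $\CC$.
\end{Lemma}

{\bf Proof:} For i) choose $z \in C$ with trivial stabilizer in $G$. By
Lemma \ref{isoLemma} there are a point $z' \in C^\sigma$ and an
isomorphism $\gamma: C \to C^\sigma$ that carries $D_z$ to the divisor
attached to $z'$. By (W4) we have $z' = \gamma z$. Comparing the
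coefficients at $sz$ and at $\gamma s z = (\gamma s \gamma^{-1})z'$ gives
$a^\sigma(\gamma s\gamma^{-1}) = a(s)$ for all $s \in G$.
\par
For ii) note that the weighted curve determines $H = H_a$ and the set
$S_0 \cup S_1$. By Lemma \ref{groupLemma} iii) it also determines
$\Alt_n$ and $H_1 = (S_0 \cup S_1)\,\Alt_n$. Finally $B_\CC = C/H$, and
$\Sigma$ is the branch set of $C/H_1 \to C/H$.
\hfill $\Box$

\begin{Lemma} \label{fivepoints}
Let $\alpha \in \ol{\QQ} \sms \{0,1\}$. For all but finitely many
$x \in \QQ$ the sets $\Sigma_{\alpha'} = \{\infty,0,1,\alpha',x\}$, where
$\alpha'$ runs through the conjugates of $\alpha$, have the following
property: a M\"obius transformation that maps $\Sigma_{\alpha'}$ to
$\Sigma_{\alpha''}$ is the identity, and $\alpha' = \alpha''$.
\end{Lemma}

{\bf Proof:} Whether a given bijection between two such sets extends to a
M\"obius transformation $\mu$ is an algebraic condition on $x$ over
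$\ol{\QQ}$. So it suffices to treat a transcendental $x$. Then the first
four points form the only quadruple with algebraic cross-ratio. Hence
$\mu$ is defined over $\ol{\QQ}$ and fixes $x$, which forces $\mu$ to be
the identity.
\hfill $\Box$

\begin{Thm} \label{fieldThm}
For every number field $K \subset \ol{\QQ}$ there is an exceptional
curve $Z \cong \PP^1$ in some $M_g$ whose stabilizer in $G_\QQ$ is $G_K$.
In particular $G_\QQ$ acts faithfully on the set of exceptional
projective lines.
\end{Thm}

{\bf Proof:} Write $K = \QQ(\alpha)$ with $\alpha \neq 0,1$. Apply section
\ref{Every} to $B = \PP^1_K$ and the set $\Sigma_\alpha$ of Lemma
\ref{fivepoints}. The resulting curve $Z$ is defined over $K$. If
$Z^\sigma = Z$, then $\Sigma_{\sigma(\alpha)}$ is M\"obius equivalent to
$\Sigma_\alpha$ by Lemma \ref{recoverLemma}. Hence $\sigma(\alpha) = \alpha$.
\hfill $\Box$

\section{Comparison of fundamental groups} \label{Fund}

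We return to the Kodaira fibration $f: X \to R$ of $(2)$.

\begin{Prop} \label{rigidProp}
We have $H^1(X,T_X) = 0$. In particular $X$ can be defined over
$\ol{\QQ}$.
\end{Prop}

{\bf Proof:} Push forward $0 \to T_{X/R} \to T_X \to f^*T_R \to 0$. Since
the Kodaira-Spencer map is injective, we get $f_*T_X = 0$ and an exact
sequence
$$ 0 \to \cN \to R^1f_*T_X \to T_R \otimes R^1f_*\cO_X \to 0. $$
The bundle $\cN$ is negative by Lemma \ref{negLemma}. So is the bundle on
the right, because $R^1f_*\cO_X$ is dual to the Hodge bundle, which is
nef. Hence $H^1(X,T_X) = H^0(R,R^1f_*T_X) = 0$. The surface $X$ is thus an
isolated point of the moduli space of surfaces of general type.
\hfill $\Box$
\par\medskip
From now on we choose $R$ of genus greater than $g$.

\begin{Lemma} \label{piLemma}
If $\pi_1(X) \cong \pi_1(X^\sigma)$, then $(C^\sigma,a^\sigma)$ is
isomorphic to $(C,a)$ or to its complex conjugate.
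\end{Lemma}

{\bf Proof:} The conjugate fibration $X^\sigma \to R^\sigma$ has the same
structure as $f$, with $(C^\sigma,a^\sigma)$ in place of $(C,a)$. Let
$\theta$ be an isomorphism of the fundamental groups. We follow it through
the construction.
\par
{\em The fibration.} Let $F \subset \pi_1(X)$ be the fundamental group of
a fibre. The image of $\theta(F)$ in $\pi_1(R^\sigma)$ is a normal
subgroup with at most $2g$ generators. A finitely generated normal
subgroup of a surface group is trivial or of finite index, and the second
case is excluded by the genus of $R$. The same applies to $\theta^{-1}$.
So $\theta$ identifies the fibre groups and the monodromy representations
in $\Out(F)$.
\par
{\em The deck group.} We claim that $A$ is the centralizer of the
monodromy in the mapping class group $\Out^+(F)$. It is clearly contained
in it. By \cite{IS88}, two non-constant holomorphic maps from the
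universal cover of $R$ to Teichm\"uller space coincide if they are
equivariant for the same monodromy. So an element of the centralizer fixes
the image of the classifying map pointwise, and it is an automorphism of
the general fibre. The automorphism group of that fibre is $A$, by the
proof of Prop.\ \ref{embedProp}.
\par
Let $\Pi$ be the group of all lifts of elements of $A$ to the universal
cover of $X$. It is an extension of $A \times \pi_1(R)$ by $F$. As $F$ has
trivial centre, this extension is determined by the map
$A \times \pi_1(R) \to \Out(F)$. Therefore $\theta$ extends to an
isomorphism between $\Pi$ and the corresponding group of $X^\sigma$. It
respects the kernel $E$ of $\Pi \to \pi_1(R)$. This kernel is the Fuchsian
group of the orbifold $Y_z/A$, and it contains all torsion elements of
$\Pi$.
\par
{\em The branch curves.} The conjugacy classes of maximal finite subgroups
of $\Pi$ are those of the inertia groups $I_s$ of the curves $\Gamma_s$.
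So $\theta$ induces a bijection $s \mapsto s'$ from $S$ to $S^\sigma$. The
quotient of $\Pi$ by the subgroup generated by its torsion is
$\pi_1(C) \times \pi_1(R)$. The first factor is the image of $E$, and the
second is the centralizer of the first. Hence $\theta$ induces
isomorphisms $\theta_C$ and $\theta_R$ on the two factors.
\par
The stabilizer in $\Pi$ of the lift of $\Gamma_s$ fixed by $I_s$
centralizes $I_s$ and maps onto $\pi_1(R)$. It is the whole centralizer,
because $I_s$ is its own centralizer in $E$. Its image in
$\pi_1(C) \times \pi_1(R)$ is the graph of $(s\zeta)_*$. It follows that,
up to inner automorphisms,
$$ \theta_C \circ (s\zeta)_* = (s'\zeta^\sigma)_* \circ \theta_R
\qquad \text{for all } s \in S. \eqno(6) $$
\par
{\em The weights.} An isomorphism of cocompact Fuchsian groups is induced
by a homeomorphism of $\HH$ (\cite{Ma67}). So $\theta$ sends the positive
generators of the groups $I_s$ either all to positive or all to negative
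generators. The image in $A$ of the positive generator of $I_s$ is
$a(s)e$. Hence $a^\sigma(s') \equiv u\,a(s)$ for some $u \in \FF_p^*$ and
all $s$. As in Lemma \ref{isoLemma} this gives $a^\sigma(s') = a(s)$. In
particular $1' = 1$.
\par
Comparing $(6)$ for $s$ and for $1$, we see that
$\theta_C s_* \theta_C^{-1}$ and $s'_*$ agree, up to an inner automorphism,
on a subgroup of finite index of $\pi_1(C^\sigma)$. Roots in a surface
group are unique, so they define the same outer automorphism. By (W2),
$\theta_C$ conjugates $G \subset \Out(\pi_1(C))$ to $G^\sigma$, and it
carries $a$ to $a^\sigma$. It therefore extends to an isomorphism between
the preimages of $G$ and $G^\sigma$ in the automorphism groups of
$\pi_1(C)$ and $\pi_1(C^\sigma)$. By (W1) these preimages are triangle
groups. An isomorphism of triangle groups is induced by an isometry of
$\HH$, which is holomorphic or antiholomorphic. This proves the lemma.
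\hfill $\Box$

\begin{Thm} \label{piThm}
Let $\sigma \in G_\QQ$ be neither the identity nor complex conjugation.
Then there is a Kodaira fibred surface $X$ over $\ol{\QQ}$ with
$H^1(X,T_X)=0$ such that $\pi_1(X)$ and $\pi_1(X^\sigma)$ are not
isomorphic.
\end{Thm}

{\bf Proof:} The field $\ol{\QQ}$ is not the union of two proper subfields.
So there is $\alpha$ with $\sigma(\alpha) \notin \{\alpha,\ol{\alpha}\}$.
Let $X$ be the surface attached to $(\PP^1,\Sigma_\alpha)$. It has
$H^1(X,T_X) = 0$ by Prop.\ \ref{rigidProp}. If the two groups were
isomorphic, Lemmas \ref{piLemma} and \ref{recoverLemma} would make
$\Sigma_{\sigma(\alpha)}$ M\"obius equivalent to $\Sigma_\alpha$ or to
$\Sigma_{\ol{\alpha}}$. This contradicts Lemma \ref{fivepoints}.
\hfill $\Box$

\begin{Rem} {\rm
The two exceptions are necessary, since $X$ and its complex conjugate are
homeomorphic. The groups $\pi_1(X)$ and $\pi_1(X^\sigma)$ always have the
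same profinite completion. Profinite rigidity of such groups is discussed
in section 8 of \cite{HLPSV25}.}
\end{Rem}

\begin{thebibliography}{HLPSV25}

\bibitem[BCG15]{BCG15} I.~Bauer, F.~Catanese, F.~Grunewald, {\em Faithful
actions of the absolute Galois group on connected components of moduli
spaces}, Invent.\ Math.\ 199 (2015).

\bibitem[Be79]{Be79} G.~V.~Belyi, {\em On Galois extensions of a maximal
cyclotomic field}, Izv.\ Akad.\ Nauk SSSR Ser.\ Mat.\ 43 (1979).

\bibitem[CT12]{CT12} A.-M.~Castravet, J.~Tevelev, {\em Rigid curves on
$\ol{M}_{0,n}$ and arithmetic breaks}, Contemp.\ Math.\ 564 (2012).

\bibitem[CR09]{CR09} F.~Catanese, S.~Rollenske, {\em Double Kodaira
fibrations}, J.~Reine Angew.\ Math.\ 628 (2009), arXiv:math/0611428.

\bibitem[DDH89]{DDH89} S.~Diaz, R.~Donagi, D.~Harbater, {\em Every curve is
a Hurwitz space}, Duke Math.\ J.\ 59 (1989).

\bibitem[EM12]{EM12} J.~S.~Ellenberg, D.~B.~McReynolds, {\em Arithmetic
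Veech sublattices of ${\rm SL}(2,\ZZ)$}, Duke Math.\ J.\ 161 (2012).

\bibitem[EV90]{EV90} H.~Esnault, E.~Viehweg, {\em Effective bounds for
semipositive sheaves and for the height of points on curves over complex
function fields}, Compositio Math.\ 76 (1990).

\bibitem[Go20]{Go20} G.~Gonz\'alez-Diez, {\em Galois action on universal
covers of Kodaira fibrations}, Duke Math.\ J.\ 169 (2020).

\bibitem[GJ15]{GJ15} G.~Gonz\'alez-Diez, A.~Jaikin-Zapirain, {\em The
absolute Galois group acts faithfully on regular dessins and on Beauville
surfaces}, Proc.\ London Math.\ Soc.\ 111 (2015).

\bibitem[Gr62]{Gr62} H.~Grauert, {\em \"Uber Modifikationen und
exzeptionelle analytische Mengen}, Math.\ Ann.\ 146 (1962).

\bibitem[Ha71]{Ha71} R.~Hartshorne, {\em Ample vector bundles on curves},
Nagoya Math.\ J.\ 43 (1971).

\bibitem[HLPSV25]{HLPSV25} S.~Hughes, C.~Llosa Isenrich, P.~Py, M.~Stover,
S.~Vidussi, {\em Profinite rigidity of K\"ahler groups: Riemann surfaces
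and subdirect products}, arXiv:2501.13761.

\bibitem[IS88]{IS88} Y.~Imayoshi, H.~Shiga, {\em A finiteness theorem for
holomorphic families of Riemann surfaces}, in: Holomorphic functions and
moduli II, MSRI Publ.\ 11, Springer (1988).

\bibitem[Ko67]{Ko67} K.~Kodaira, {\em A certain type of irregular algebraic
surfaces}, J.~Analyse Math.\ 19 (1967).

\bibitem[LO08]{LO08} F.~Liu, B.~Osserman, {\em The irreducibility of
certain pure-cycle Hurwitz spaces}, Amer.\ J.\ Math.\ 130 (2008).

\bibitem[Ma67]{Ma67} A.~M.~Macbeath, {\em The classification of
non-euclidean plane crystallographic groups}, Canad.\ J.\ Math.\ 19 (1967).

\bibitem[Mc09]{Mc09} C.~T.~McMullen, {\em Rigidity of Teichm\"uller
curves}, Math.\ Res.\ Lett.\ 16 (2009).

\bibitem[M\"o05]{Mo05} M.~M\"oller, {\em Teichm\"uller curves, Galois
actions and $\widehat{GT}$-relations}, Math.\ Nachr.\ 278 (2005).

\bibitem[Oo74]{Oo74} F.~Oort, {\em Subvarieties of moduli spaces},
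Invent.\ Math.\ 24 (1974).

\bibitem[Si72]{Si72} D.~Singerman, {\em Finitely maximal Fuchsian groups},
J.~London Math.\ Soc.\ (2) 6 (1972).

\end{thebibliography}

\end{document}
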